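# Pulse Realignment and Asymptotic Stability of Multi-Channel Solitons in Bit-Parallel-Wavelength Fiber Links

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the exact $N$-component solitons of the nonintegrable coupled nonlinear Schrödinger equations for a bit-parallel-wavelength link are asymptotically stable in the energy space if and only if the channel dispersions are not all equal. This holds for every $N\ge2$ and every distribution of power, with no spectral assumption. Consequently, the timing errors caused by a small walk-off tend to zero along the fiber.

---

A bit-parallel-wavelength (BPW) link sends the $N$ bits of a word through one fiber as pulses of different colours. These pulses must arrive together although their group velocities differ. Cross-phase modulation can bind them [1,2]. Kivshar and Ostrovskaya [3] described the bound states as multi-component solitons, found an exact family of them, and supported their robustness to walk-off by an escape-velocity estimate and by simulations.

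Later work gave a linear stability criterion [4], proofs of orbital stability [5], and perturbative and numerical studies of internal modes [6]. Orbital stability keeps a timing error small, but allows it to oscillate forever. Its disappearance is a question of *asymptotic* stability. That property is known for localized perturbations of the integrable scalar and Manakov equations [7], and in the energy space for several nonintegrable scalar equations [8,9]. We know of no such theorem for the solitons of Ref. [3].

This Letter settles the question for the whole exact family. The main new step is a nonperturbative proof that unequal dispersions leave the soliton with no internal mode, embedded eigenvalue, or threshold resonance. For the nonlinear step we adapt the method of Cuccagna and Maeda [9], which combines Kato smoothing with the virial inequality of Kowalczyk, Martel, and Muñoz [10].

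The model of Ref. [3], with the sign of dispersion that supports bright pulses, is
$$
i(\partial_z+\delta_j\partial_t)A_j+\frac{\alpha_j}{2}\partial_t^2A_j+\Big(\gamma_j|A_j|^2+\beta\sum_{m\ne j}\gamma_m|A_m|^2\Big)A_j=0, \tag{1}
$$
where $1\le j\le N$, $\alpha_j,\gamma_j>0$, and $\beta=2$. We also allow other $\beta>1$. The substitution $A_j=\sqrt{2/\gamma_j}\,\psi_j\exp[-i\delta_j(t-\delta_jz/2)/\alpha_j]$ moves the walk-off $\delta_j$ into the initial data:
$$
i\partial_z\psi_j+d_j\psi_j''+2\sum_mB_{jm}|\psi_m|^2\psi_j=0. \tag{2}
$$
Here $d_j=\alpha_j/2$, $B_{jj}=1$, and $B_{jm}=\beta$ for $m\neq j$. This system is globally well posed in $H^1$. We write $S=\operatorname{sech}t$, $T=\tanh t$, $\rho=S^{1/4}$, and $D=\operatorname{diag}(d_j)$. Unmarked norms and scalar products are those of $L^2(dt)$.

Solitons have the form $\psi_j=e^{i\lambda_jz}\Phi_j(t)$. The *exact solitons* are $\Phi_j=\sqrt{a_j}\,S$, $\lambda_j=d_j$, where $Ba=d$ and all $a_j>0$. Other widths follow by scaling. After rescaling $z$ and $\psi$ we may assume
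$$
\sum_ja_j=1,\qquad d_j=\beta-(\beta-1)a_j=\frac{\beta}{1+r_j},\qquad r_j=\frac{(\beta-1)a_j}{d_j}. \tag{3}
$$
We have $0<r_j<1$ whenever $\beta\le2$, and also whenever the $d_j$ are equal. As shown below, each exact soliton lies in a smooth family $\Phi_\lambda$, with $\lambda$ near $d$.

We call $\Phi_{\lambda^0}$ *asymptotically stable* if every input at a sufficiently small $H^1$ distance $\varepsilon$ from it evolves as
$$
\psi_j(z,t+\tau)=e^{i\vartheta_j+ivt/2d_j}\big[\Phi_{\lambda,j}(t)+\eta_j(z,t)\big], \tag{4}
$$
where $\tau,\vartheta,\lambda,v$ depend on $z$, the parameters $\lambda$ and $v$ converge as $z\to\infty$, $\eta\to0$ uniformly on bounded intervals, and
$$
\|\eta\|_{H^1}+|\lambda-\lambda^0|+|v|\le C\varepsilon,\qquad\int_0^\infty\|\rho\eta\|_{H^1}^2\,dz\le C\varepsilon^2. \tag{5}
$$
Our results, for every $N\ge2$, are the following.

**(I)** *Let $1<\beta\le2$. An exact soliton is asymptotically stable if and only if the dispersions $d_j$ are not all equal.*

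**(II)** *Let $\beta>1$ and let all $d_j$ be equal. For $\lambda$ sufficiently close to $d$, the soliton $\Phi_\lambda$ is asymptotically stable if and only if the $\lambda_j$ are not all equal.*

The "only if" parts come from a known obstruction [8,9]. For equal dispersions, $\psi_j=\sqrt{a_j}\,\psi(d_1z,t)$ solves Eq. (2) when $\psi$ is the scalar two-soliton solution [11]
$$
\psi=\frac{2(1-b^2)\,(e^{iz}\cosh bt+b\,e^{ib^2z}\cosh t)}{(1-b)^2\cosh(1+b)t+(1+b)^2\cosh(1-b)t+4b\cos(1-b^2)z}.
$$
At $z=0$ it tends to $S$ in $H^1$ as $b\to0$. Its modulus is even in $t$, and periodic but not constant in $z$, so it does not converge to translates of one profile. Equal $\lambda_j$ in (II) reduce to this case by scaling.

To prove the "if" parts, we first collect the standard properties of the linearization. Put
$$
(L_-)_j=-d_j\partial_t^2+\lambda_j-2\sum_mB_{jm}\Phi_m^2,\qquad V_{jm}=2\Phi_jB_{jm}\Phi_m,\qquad L_+=L_--2V.
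$$
At an exact soliton, $L_-=DH$ and $L_+=D^{1/2}(H-4S^2\Theta)D^{1/2}$, where
$$
H=-\partial_t^2+1-2S^2,\qquad\Theta_{jm}=B_{jm}\sqrt{a_ja_m/d_jd_m}.
$$
The matrix $\Theta$ has eigenvalue $1$ on the vector $(\sqrt{a_jd_j})$. Its other eigenvalues are negative, because it is congruent to $B$. The operator $H\ge0$ has kernel $S$, and $H-4S^2$ has kernel $S'$. On $S^\perp$ the form of $H-4S^2$ is nonnegative and vanishes only on multiples of $S'$ [12].

Thus $L_+$ is invertible on even functions. The implicit function theorem, in $H^2$ with weight $S^{-7/8}$, gives the even family $\Phi_\lambda$. These profiles and their derivatives, multiplied by any power of $t$, are $O(S^{3/4})$. With $\mathbf e_j$ the coordinate vectors,
$$
L_-(\Phi_j\mathbf e_j)=0,\quad L_+\Phi'=0,\quad L_-(tD^{-1}\Phi)=-2\Phi',\quad L_+\partial_{\lambda_j}\Phi=-\Phi_j\mathbf e_j. \tag{6}
$$
The matrix $\partial\|\Phi_j\|^2/\partial\lambda_m$ is invertible at $\lambda=d$. Otherwise a nonzero even combination $p$ of the $\partial_{\lambda_m}\Phi$ would satisfy $p_j\perp\Phi_j$ for all $j$ and $\langle L_+p,p\rangle=0$, contrary to the facts just quoted.

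Let $O_\Phi(p,q)$ be the list of the $2N+2$ numbers $\langle p_j,\Phi_j\rangle$, $\langle p,tD^{-1}\Phi\rangle$, $\langle q,\partial_{\lambda_j}\Phi\rangle$, $\langle q,\Phi'\rangle$. It follows that
$$
\langle L_+p,p\rangle+\langle L_-q,q\rangle\ge c\|p+iq\|_{H^1}^2\quad\text{if }O_\Phi(p,q)=0. \tag{7}
$$
This inequality and the invertibility persist for $\lambda$ near $d$.

A linear perturbation $u^+e^{-i\omega z}+\overline{u^-}e^{i\omega z}$ with real $\omega$ obeys
$$
(\mathcal M_\omega u)^\pm\equiv(L_-\mp\omega)u^\pm-V(u^++u^-)=0. \tag{8}
$$
We call the component $u_j^\pm$ *closed*, *at threshold*, or *open* when $\kappa^2=(\lambda_j\mp\omega)/d_j$ is positive, zero, or negative. A *trapped wave* is a nonzero bounded solution with $\omega\ne0$ whose open components tend to zero at infinity. This covers internal modes, embedded eigenvalues, and threshold resonances. The central statement is:

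**(III)** *An exact soliton with all $r_j\in(0,1)$ has no trapped wave unless all $d_j$ are equal. In that case the only ones with $\omega>0$ have $\omega=d_1$ and are multiples of $u_j^+=\sqrt{a_j}\,T^2$, $u_j^-=-\sqrt{a_j}\,S^2$.*

To prove (III), we may take $\omega>0$ and $u$ real, and either even or odd. Write $(u_j^+,u_j^-)=\sqrt{a_j}\,(f_j,b_j)$ and $\nu_j=\omega/d_j$. Equation (8) becomes
$$
(H-\nu_j)f_j=(H+\nu_j)b_j=2Sg_j, \tag{9}
$$
$$
h_j=S(f_j+b_j),\qquad X=\sum_ma_mh_m,\qquad g_j=(1+r_j)X-r_jh_j. \tag{10}
$$
By variation of constants, closed components decay exponentially. Open components, their derivatives, and the derivatives of threshold components are $O(S^2)$. These rates justify the integrations by parts below.

First, we consider *even* waves. We use the Darboux factorization familiar from the scalar problem [8,13]. Let $Q=\partial_t+T$, so that $Q^*Q=H$ and $QQ^*=1-\partial_t^2$. Direct calculation gives
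$$
G\equiv QS^2Q^*=-S\partial_t^2S,\qquad(1-\partial_t^2)^2=H^2+4G.
$$
The odd functions $y_j=Q(f_j-b_j)/\nu_j$ satisfy $Q^*y_j=f_j+b_j$. Applying $Q$ to the sum of the two equations (9), we find
$$
(H^2-\nu_j^2)y_j+4(1+r_j)G(y_j-Y)=0,\qquad Y=\sum_ma_my_m. \tag{11}
$$
Introduce the antisymmetric operator
$$
\Gamma=\phi\,\partial_t+\tfrac12\phi',\qquad\phi=\frac{t-T}{T^2}=\sum_{n\ge0}\frac{T^{2n+1}}{2n+3},
$$
which is chosen so that $\Gamma T=T/2$. Pair Eq. (11) with $a_j\Gamma y_j/(1+r_j)$ and sum over $j$. If $\nu_j\ne1$, then $y_j$ decays and $\langle y_j,\Gamma y_j\rangle=0$. Hence
$$
\sum_j\frac{a_j}{1+r_j}\langle(H^2-1)y_j,\Gamma y_j\rangle+4\sum_ja_j\langle G(y_j-Y),\Gamma(y_j-Y)\rangle=0. \tag{12}
$$

Both forms in Eq. (12) are nonnegative. For the first, put $x=T^2(y/T)'$, which is $O(t^3)$ at the origin. Then $(H-1)y=-x'/T$. The commutator $[H,\Gamma]$ is symmetric, has principal part $-2\partial_t\phi'\partial_t$, and annihilates $T$. Therefore $[H,\Gamma]y=-2(\phi'x)'/T$. Writing $H^2-1=(H-1)^2+2(H-1)$, we obtain
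$$
\langle(H^2-1)y,\Gamma y\rangle=\int\Big[\frac{2\phi'}{T^2}(x'^2+x^2)-\Big(\frac{\phi''}{T^2}\Big)'x^2\Big]dt. \tag{13}
$$
Now $\phi''=S^2\sum_{n\ge1}c_nT^{2n-1}$, where $c_n=8n/[(2n+1)(2n+3)]$ decreases with $n$. So $\phi'\ge\phi'(0)=1/3$, and
$$
\phi''/T^2=c_1/T-\sum_{n\ge1}(c_n-c_{n+1})T^{2n-1}
$$
decreases on each half-line. The form (13) is thus nonnegative, and vanishes only for $y\propto T$.

For the second form, put $\zeta=Sy$. Then
$$
\langle Gy,\Gamma y\rangle=\int\big[(\phi'+\phi T)\zeta'^2-\tfrac14(\phi'+2\phi T)''\zeta^2\big]dt,
$$
$$
\tfrac14(\phi'+2\phi T)''=S^2\sum_{n\ge0}\frac{(7-2n)\,T^{2n}}{(2n+3)(2n+5)}.
$$
The terms with $n\ge5$ are nonpositive, and the sum of the first five increases with $T^2\in[0,1]$. The series is therefore at most $\frac7{15}+\frac17+\frac1{21}+\frac1{99}-\frac1{143}<\frac23$. Since $\phi'+\phi T\ge1/3$, and $\int\zeta'^2\ge2\int S^2\zeta^2$ for odd $\zeta$, this form is positive unless $y=0$.

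Equation (12) now forces $y_j=Y=cT$ for all $j$, and Eq. (11) gives $c(1-\nu_j^2)=0$. Either the wave vanishes, or all $d_j=\omega$ and it is the wave stated in (III).

Next, we consider *odd* waves, which include the relative displacements of the pulses. Let $e$ be the unit vector along $ST$, and split odd functions as $g=g_\parallel e+g_\perp$. For odd $f$ and $s>0$,
$$
\int f'^2\ge2(Sf)_\parallel^2+12\|(Sf)_\perp\|^2,\qquad\int(f'^2+s^2f^2)\ge(s+1)(s+2)\|Sf\|^2. \tag{14}
$$
The first inequality follows by expanding $f$ in Legendre polynomials of $T$. The second holds because its Euler equation has the solution $TS^s$, which is positive for $t>0$.

Put $W_j=g_j+r_jh_j=(1+r_j)X$. Since $g_j-h_j=(1+r_j)(X-h_j)$, every linear map $\mathcal T$ gives the sum rule
$$
\sum_j\frac{a_jJ_j}{(1+r_j)^2}=0,\qquad J_j=\langle\mathcal TW_j,\,g_j-h_j\rangle. \tag{15}
$$
We shall choose $\mathcal T$ so that $J_j>0$ unless $g_j=h_j=0$. Equations (15) and (9) then force the wave to vanish. Each channel can be examined separately, so we drop the index $j$.

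In an open channel, $\nu=1+k^2$. Multiply the equation for $f$ by $F=f'\sinh2t+f$. Integration gives
$$
\langle2g,SF\rangle=2\int(f'^2\cosh^2t+k^2f^2\sinh^2t),\qquad\|SF\|^2=\int(4f'^2\sinh^2t-S^2f^2).
$$
From $\|2g-SF\|^2\ge0$ and (14),
$$
4\|g\|^2\ge\int(4f'^2+S^2f^2)\ge9(Sf)_\parallel^2+49\|(Sf)_\perp\|^2. \tag{16}
$$
For $\nu\ge1$, pairing the equation for $b$ with $b$ and using (14) gives
$$
(2+3\sqrt2)\|Sb\|\le2\|g\|,\qquad2(Sb)_\parallel^2+12\|(Sb)_\perp\|^2\le2\langle g,Sb\rangle. \tag{17}
$$

If $\omega>\beta$, every $f_j$ is open. Then $\|h\|\le[\frac23+\frac2{2+3\sqrt2}]\|g\|$, and the constant is less than $1$. Hence $J=\|g\|^2-(1-r)\langle g,h\rangle-r\|h\|^2$ has the required sign when $\mathcal T$ is the identity.

If $\omega\le\beta$, then $\nu\le1+r$. Let $\sigma=e+\sigma_\perp$ be the multiple of $S^2T$ with $\sigma_\parallel=1$. Then $\|\sigma\|^2=512/(45\pi^2)$, so $\|\sigma_\perp\|<0.4$. We take the oblique reflection
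$$
\mathcal TW=W-2W_\parallel\sigma .
$$

In a closed channel, $\nu<1$ and $h=Kg$, where, on odd functions,
$$
K=2S(H-\nu)^{-1}S+2S(H+\nu)^{-1}S>K_0=4SH^{-1}S\ge0 .
$$
For $w\perp e$, inequalities (14) give $\langle w,Kw\rangle\le(\frac15+\frac12)\|w\|^2$. By the Cauchy–Schwarz inequality, $\langle w,(1+rK)^{-1}w\rangle>\|w\|^2/(1+r)$ if $w\ne0$. On the other hand, $K_0\sigma=\sigma$, so $\tilde\sigma=(1+rK)^{-1}\sigma$ satisfies
$$
\langle\sigma,\tilde\sigma\rangle>\langle\tilde\sigma,(1+rK_0)\tilde\sigma\rangle\ge(1+r)\langle\sigma,\tilde\sigma\rangle^2/\|\sigma\|^2.
$$
Thus $M=[(1+r)(1+rK)^{-1}-1]/r$ is positive on $e^\perp$ and negative on $\sigma$. Since $g-h=MW$, writing $W=W_\parallel\sigma+w$ gives
$$
J=\langle w,Mw\rangle-W_\parallel^2\langle\sigma,M\sigma\rangle .
$$
This is positive unless $W=0$, in which case $g=h=0$.

There remain the channels with $\nu=1+k^2$ and $0\le k^2\le r<1$. The function $Q^*\cos kt$ is a bounded solution of $(H-\nu)f=0$. So Eq. (9) requires $g\perp\ell$, where $\ell=e+\ell_\perp$ is a multiple of $(S\cos kt)'$. With $\theta=\pi k/2$, the Fourier transforms of $S$ and $S^2$ give
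$$
\|\ell\|^2=\frac{(1+3k^2)\,\theta^{-2}\sinh^2\theta+(1+k^2)\,\theta^{-1}\tanh\theta}{2(1+k^2)^2},\qquad\langle\ell,\sigma\rangle=(1+k^2)\frac{\tanh\theta}{\theta}.
$$
For $\theta\le\pi/2$ we have the elementary bounds
$$
\frac{\sinh^2\theta}{\theta^2}\le1+\frac{\theta^2}3+\frac{\theta^4}{18},\qquad\frac1{1+\theta^2/3}\le\frac{\tanh\theta}\theta\le1-\frac{\theta^2}3+\frac{2\theta^4}{15}.
$$
The first needs checking only at $\theta=\pi/2$, because the Taylor coefficients are positive. Substitution yields
$$
\|\ell_\perp\|^2\le\frac{k^4(0.4+0.92k^2)}{(1+k^2)^2}<\frac13,\qquad\langle\ell_\perp,\sigma_\perp\rangle\ge\frac{0.175\,k^2}{1+k^2}.
$$
For $k>0$ it follows that
$$
\|\sigma_\perp-k^{-2}\ell_\perp\|^2\le0.16+\frac{0.05+0.57k^2}{(1+k^2)^2}<0.36.
$$
Since $(1+r)/2r\le k^{-2}$, convexity of the norm gives
$$
\Big\|\sigma_\perp-\frac{1+r}{2r}\,\ell_\perp\Big\|\le0.6. \tag{18}
$$
This also holds at $k=0$, where $\ell_\perp=0$.

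We now bound $h_\perp$. We have $g_\parallel=-\langle\ell_\perp,g_\perp\rangle$, so $g_\parallel^2\le\|g_\perp\|^2/3$. For $k>0$, inequality (16) gives $\|(Sf)_\perp\|\le4\|g_\perp\|/(7\sqrt3)$. For $k=0$ we have $g_\parallel=0$, and pairing Eq. (9) with $f$ gives the better bound $\|g_\perp\|/5$. By (17),
$$
12\|(Sb)_\perp\|^2-2\|g_\perp\|\,\|(Sb)_\perp\|\le g_\parallel^2/2\le\|g_\perp\|^2/6.
$$
Altogether,
$$
\|h_\perp\|\le\Big(\frac4{7\sqrt3}+\frac{1+\sqrt3}{12}\Big)\|g_\perp\|\le0.56\,\|g_\perp\|. \tag{19}
$$
Eliminating $h_\parallel=(W_\parallel-g_\parallel)/r$, we obtain
$$
J=\langle g_\perp+rh_\perp,\,g_\perp-h_\perp\rangle+\frac{W_\parallel^2}{r}-2W_\parallel E,
$$
$$
E=\Big\langle\sigma_\perp-\frac{1+r}{2r}\ell_\perp,\,g_\perp\Big\rangle-\langle\sigma_\perp,h_\perp\rangle .
$$
By (18) and (19), $|E|\le0.824\|g_\perp\|$. Minimizing over $W_\parallel$ gives
$$
J\ge\big[0.44(1-r)+r(1-0.56^2-0.824^2)\big]\|g_\perp\|^2,
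$$
and the bracket is positive. If $g_\perp=0$, then $g=0$, $h_\perp=0$, and $J=rh_\parallel^2$. This completes the proof of (III).

We next turn the absence of trapped waves into an estimate, by a compactness argument of limiting-absorption type. Write $O_\Phi(u)=O_\Phi(u^++u^-,u^+-u^-)$. By Eqs. (6), this vanishes for trapped waves.

**(IV)** *Consider a convergent sequence of solitons in the family. Let $u_n$ be compactly supported functions, or trapped waves of frequency $\omega_n$. Suppose that $\|\rho u_n\|=1$ and $\|\mathcal M_{\omega_n}u_n\|_{L^1}+|O_\Phi(u_n)|\to0$. Then a subsequence converges locally uniformly to a trapped wave of the limiting soliton.*

Indeed, each component solves $-u''+\kappa^2u=F$ with $\|F\|_{L^1}\le C$. For each root with $\operatorname{Re}\kappa\ge0$, and so for both roots when $\kappa$ is imaginary,
$$
2\kappa u=e^{-\kappa|t|}*F,\qquad2u'=-(e^{-\kappa|t|}\operatorname{sgn}t)*F. \tag{20}
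$$
Thus $|\kappa u|+|u'|\le C$. The normalization now shows that $\omega_n$ is bounded and $|u_n|\le C(1+|t|)$.

A subsequence converges locally uniformly to a solution of Eq. (8) with $\|\rho u\|=1$ and $O_\Phi(u)=0$. The functions $F$ converge in $L^1$ to exponentially decaying limits, so Eqs. (20) persist. Closed components of the limit therefore decay. For open ones $\int e^{\pm\kappa t}F=0$, so they decay too. For threshold ones $\int F=0$, so they are bounded. Finally, (7) excludes $\omega=0$. This proves (IV).

For a fixed soliton without trapped waves, (IV) implies
$$
\|\rho u\|\le C\big(\|\mathcal M_\omega u\|_{L^1}+|O_\Phi(u)|\big) \tag{21}
$$
for all real $\omega$ and all compactly supported $u\in H^2$. The constant depends on neither $\omega$ nor the support.

Statement (IV) also shows that the solitons in (II) with unequal $\lambda_j$ have no trapped waves. Suppose they had, along a sequence $\lambda\to d$. By scaling, assume $\min_j\lambda_j=d_1$. By (III) and (IV), we may assume that $\omega\to d_1$ and that the waves converge to the wave $u_*$ displayed in (III).

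Put $\kappa_j^2=(\lambda_j-\omega)/d_1$. Variation of constants gives, uniformly along the sequence,
$$
u_j^+=c_j^\pm e^{-\kappa_j|t|}+O(e^{-|t|})\qquad(\pm t>0).
$$
Local convergence forces $c_j^\pm\to\sqrt{a_j}$, so no channel is open. Hence all $\kappa_j\ge0$ and $\bar\kappa=\max_j\kappa_j>0$, while $\lambda-d$ and $\omega-d_1$ are $O(\bar\kappa^2)$. Pair Eq. (8) with $u_*$, integrate by parts, and subtract the equation for $u_*$:
$$
0=\sum_j\kappa_j^2\sqrt{a_j}\int T^2u_j^+\,dt+O(\bar\kappa^2)=2\sum_j\kappa_j\,[a_j+o(1)]+O(\bar\kappa^2).
$$
This is impossible as $\bar\kappa\to0$.

It remains to prove that a soliton $\Phi_{\lambda^0}$ satisfying (21) is asymptotically stable. We fix the parameters in Eq. (4) by requiring $O_{\Phi_\lambda}(\operatorname{Re}\eta,\operatorname{Im}\eta)=0$. Conservation of the $N$ powers and of momentum gives
$$
|\lambda(z)-\lambda(0)|+|v(z)-v(0)|\le C(\|\eta\|_{H^1}^2+\varepsilon^2).
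$$
Conservation of energy and (7) then give the first bound in (5) for all $z$. This is Weinstein's orbital stability argument [12].

With dots denoting $z$-derivatives, the remainder obeys
$$
i\dot\eta=L_-\eta-V(\eta+\bar\eta)+\Omega(\Phi+\eta)-i\dot\lambda\cdot\partial_\lambda\Phi-2(B|\eta|^2)\eta+O(S^{3/4}|\eta|^2), \tag{22}
$$
where the cubic term is understood componentwise and
$$
\Omega_j=i(\dot\tau-v)\partial_t+\mu_j+\frac{\dot v\,t}{2d_j},\qquad\mu_j=\dot\vartheta_j-\lambda_j+\frac{v^2-2v\dot\tau}{4d_j}.
$$
When we differentiate the orthogonality conditions, the terms linear in $\eta$ cancel by Eqs. (6). The leading matrix of the resulting system is invertible, by parity and the invertibility of $\partial\|\Phi_j\|^2/\partial\lambda_m$. Therefore
$$
\mu\equiv|\dot\tau-v|+|\dot v|+|\dot\lambda|+\sum_j|\mu_j|\le C\|\rho\eta\|^2. \tag{23}
$$

We now apply the virial argument of Refs. [8,10]. For a large $R\ge8$, put
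$$
w=S^{1/R}\eta,\quad\mathcal N=\|w'\|+\|\rho\eta\|,\quad\Psi=\int_0^tS^{2/R},\quad I=\sum_j\operatorname{Im}\int\Psi\,\bar\eta_j\eta_j'\,dt.
$$
Constants $C$ are independent of $R$, while $C_R$ may depend on it. We have $\|\rho\eta'\|\le\mathcal N$, $|\Psi|\le\min(|t|,CR)$, and $|I|\le CR\varepsilon^2$. Equation (22) gives
$$
\dot I=\sum_jd_j\int\Big(2|w_j'|^2-\frac{S^2}R|w_j|^2\Big)-\int S^{2/R}\sum_{j,m}B_{jm}|\eta_j|^2|\eta_m|^2+O\big(R\varepsilon^2\mu+\|\rho\eta\|\mathcal N\big).
$$
As usual, this extends from smooth solutions to $H^1$ by approximation. The first error comes from $\Omega\eta$. The second comes from the terms bounded by $CS^{3/4}(|\eta|+\mu)$.

For the quartic term, note that $S^{1/R}$ is comparable to $e^{-|t|/R}$. Integration by parts on each half-line gives
$$
\int e^{2|t|/R}|w|^4\le2R\int e^{2|t|/R}|w|^3|w'|.
$$
By the Cauchy–Schwarz inequality, $\int S^{2/R}|\eta|^4\le CR^2\varepsilon^2\|w'\|^2$. If $R\varepsilon$ is small, integration in $z$ therefore yields, for every $Z>2$,
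$$
\int_0^Z\mathcal N^2dz\le CR\varepsilon^2+C\int_0^Z\|\rho\eta\|^2dz. \tag{24}
$$

To estimate the last integral, we cut off the solution as in Ref. [9]. Let $\xi=\chi_0(z)\chi(t/R)\eta$. Here $\chi$ is smooth, equals $1$ on $[-1,1]$, and vanishes outside $[-2,2]$. The function $\chi_0$ equals $1$ on $[1,Z-1]$, vanishes outside $[0,Z]$, and is linear in between.

Since $|w(t)|\le C(1+|t|)^{1/2}\mathcal N$, the $L^2$ norms of $\eta'$ and $\eta/R$ on $|t|\le2R$ are at most $C\mathcal N$. Also $\|\rho\,[1-\chi(t/R)]\eta\|\le C\mathcal N/R$. Now freeze $L_-$, $V$, and $O_\Phi$ at $\lambda^0$. Equations (22) and (23) give
$$
\|i\dot\xi-L_-\xi+V(\xi+\bar\xi)\|\le(C/R+C_R\varepsilon)\,\mathcal N+C\varepsilon|\dot\chi_0|,
$$
$$
|O_\Phi(\operatorname{Re}\xi,\operatorname{Im}\xi)|\le C(1/R+\varepsilon)\,\mathcal N.
$$
In the first line, $C/R$ accounts for the commutator of $\partial_t^2$ with the cutoff. Every other term carries a factor $\varepsilon$.

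Take the Fourier transform of $(\xi,\bar\xi)$ in $z$ and apply (21) at each frequency. On $|t|\le2R$ the $L^1$ norm is at most $2\sqrt R$ times the $L^2$ norm. Plancherel's theorem then gives
$$
\int_0^Z\|\rho\eta\|^2dz\le C_R\varepsilon^2+(C/R+C_R\varepsilon^2)\int_0^Z\mathcal N^2dz. \tag{25}
$$
Choose $R$ large and then $\varepsilon$ small. Inequalities (24) and (25) give $\int_0^\infty\mathcal N^2dz\le C_R\varepsilon^2$, which is the second bound in (5).

By (23), $\lambda$ and $v$ converge. The integrable function $\|\rho\eta\|^2$ has a bounded derivative by Eq. (22), so it tends to zero. Since $\eta$ is bounded in $H^1$, it tends to zero locally uniformly. This proves (I) and (II).

Let us return to the link. Launch one of these stable solitons into Eq. (1) with mismatches $\delta_j$ and timing errors $t_j$, so that $\psi_j(0,t)=\Phi_j(t-t_j)e^{i\delta_jt/\alpha_j}$. Then $\varepsilon\le C\max_j(|\delta_j|+|t_j|)$, and we assume this is small. Each limiting profile has its only global maximum at the origin, because it is even and $C^2$-close to $\sqrt{a_j}\,S$. Equations (4) and (5) therefore place the peaks of all $N$ pulses at $\tau(z)+o(1)$, and $\dot\tau$ converges. The power in channel $j$ equals $\|\Phi_{\lambda,j}\|^2+\|\eta_j\|^2$, so each pulse loses only $O(\varepsilon^2)$ of it.

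In conclusion, every exact BPW soliton restores the alignment of its pulses after a small disturbance, provided the channel dispersions are not all equal. When they are equal, asymptotic stability fails for the exact soliton but holds for all nearby solitons with unequal propagation constants. The proof gives no numerical value for the admissible walk-off and no pointwise decay rate. It also does not cover the branches of Ref. [3] that lie far from the exact family.

---

[1] C. R. Menyuk, Opt. Lett. **12**, 614 (1987).

[2] C. Yeh and L. Bergman, J. Appl. Phys. **80**, 3174 (1996).

[3] Yu. S. Kivshar and E. A. Ostrovskaya, *Pulse shepherding and multi-channel soliton transmission in bit-parallel-wavelength optical fiber links*, arXiv preprint (1999); E. A. Ostrovskaya, Yu. S. Kivshar, D. Mihalache, and L.-C. Crasovan, IEEE J. Sel. Top. Quantum Electron. **8**, 591 (2002).

[4] D. E. Pelinovsky and Yu. S. Kivshar, Phys. Rev. E **62**, 8668 (2000).

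[5] M. Ohta, Nonlinear Anal. **26**, 933 (1996); L. Maia, E. Montefusco, and B. Pellacci, arXiv:0809.3320; S. De Bièvre and S. Rota Nodari, arXiv:1605.02523.

[6] J. Yang, Stud. Appl. Math. **98**, 61 (1997); D. E. Pelinovsky and J. Yang, Stud. Appl. Math. **105**, 245 (2000).

[7] S. Cuccagna and D. E. Pelinovsky, Appl. Anal. **93**, 791 (2014); Y. Li, arXiv:2510.17763; Y. Huang, L. Ling, and H. Su, arXiv:2609.16480.

[8] Y. Martel, Probab. Math. Phys. **3**, 839 (2022); G. Rialland, arXiv:2404.13980.

[9] S. Cuccagna and M. Maeda, arXiv:2404.14287.

[10] M. Kowalczyk, Y. Martel, and C. Muñoz, J. Eur. Math. Soc. **24**, 2133 (2022).

[11] V. E. Zakharov and A. B. Shabat, Sov. Phys. JETP **34**, 62 (1972); J. Satsuma and N. Yajima, Prog. Theor. Phys. Suppl. **55**, 284 (1974).

[12] M. I. Weinstein, SIAM J. Math. Anal. **16**, 472 (1985); Commun. Pure Appl. Math. **39**, 51 (1986).

[13] S.-M. Chang, S. Gustafson, K. Nakanishi, and T.-P. Tsai, SIAM J. Math. Anal. **39**, 1070 (2007).
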